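# Absolutely continuous spectrum for the Anderson model on a tree: arbitrary distributions and the optimal energy range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at weak disorder the Anderson model on the Bethe lattice of degree $K+1$ has purely absolutely continuous spectrum in any given compact subinterval of $(-K-1,K+1)$, with no assumption on the single site distribution. If the support of the distribution has diameter at most $(\sqrt K-1)^2$, the whole spectrum is purely absolutely continuous. Both constants are optimal.

## Model and statement of main results

Klein [K] proved that the Anderson model on the Bethe lattice of degree $K+1$ has purely absolutely continuous spectrum at weak disorder in compact subintervals of $(-2\sqrt K,2\sqrt K)$. Froese, Hasler and Spitzer [FHS] gave a geometric proof for $K=2$ under a moment condition. For other approaches see [ASW], [KLW], [JLW] and [JL].

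Larger energies have been reached when the single site distribution has a regular density. Aizenman [A] proved localization at weak disorder beyond $\pm(K+1)$. Aizenman and Warzel [AW1] showed that resonances create absolutely continuous spectrum up to these energies. For potentials with support $[-M,M]$ and $M<(\sqrt K-1)^2/2$ they also proved purity near the spectral edges, and they suggested that at weak disorder the whole spectrum is absolutely continuous. The closest result to ours is that of Drogin and Smart [DS], who proved purity in compact subintervals of $(-K-1,K+1)$ for potentials with a regular density and a sufficiently small fourth moment. Their hypotheses exclude Bernoulli and heavy tailed distributions.

In this paper we remove both the regularity and the moment assumptions. We also find the exact width up to which every bounded random potential has purely absolutely continuous spectrum.

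Let $\mathbb B$ be the tree in which every vertex has $K+1$ neighbours, $K\ge2$, with distance $d$ and origin $0$. On $\ell^2(\mathbb B)$ let
$$H=\Delta+q,\qquad (\Delta f)(x)=\sum_{y\sim x}f(y),$$
where the $q(x)$ are independent real random variables with common distribution $\nu$. The spectrum of $\Delta$ is $[-2\sqrt K,2\sqrt K]$ and is purely absolutely continuous. Almost surely $\sigma(H)=\sigma(\Delta)+\operatorname{supp}\nu$.

**Theorem 1.** *For every $0<E<K+1$ there is a $\delta=\delta(K,E)>0$ such that, if $\nu(\{|q|>\delta\})\le\delta$, then almost surely the spectrum of $H$ in $[-E,E]$ is purely absolutely continuous. In particular this holds for $\Delta+kq$, with any fixed distribution of $q$, when $|k|$ is small.*

**Theorem 2.** *Suppose that $\operatorname{supp}\nu\subseteq[-M,M]$.*

*(i) If $M<(\sqrt K-1)^2$, then almost surely the spectrum of $H$ in $(-K-1+M,\,K+1-M)$ is purely absolutely continuous.*

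*(ii) If $M\le(\sqrt K-1)^2/2$, then almost surely the whole spectrum of $H$ is purely absolutely continuous.*

The method also removes the density assumption from the uniform form of the Lyapunov exponent criterion of [AW1]. For $\lambda$ in the upper half plane $\mathbb H$ put $L(\lambda)=-\mathbb E\log|\Gamma|$, where $\Gamma$ is the forward Green function defined below.

**Theorem 3.** *Let $\nu$ have compact support and let $I$ be a bounded open interval. If $\limsup_{\eta\downarrow0}\sup_{t\in I}L(t+i\eta)<\log K$, then almost surely the spectrum of $H$ in $I$ is purely absolutely continuous.*

Optimality follows from the method of [A], in the following form.

**Proposition 4.** *Let $M>0$ and $E>K+1$. If $\epsilon$ is small enough and $\nu=(1-\epsilon)\,\mathrm{Unif}[0,\epsilon]+\epsilon\,\mathrm{Unif}[0,2M]$, then almost surely the spectrum of $H$ in $(E,\infty)$ is pure point.*

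Here $\sigma(H)=[-2\sqrt K,2\sqrt K+2M]$. Taking $M$ large and subtracting a small constant from $q$ shows that Theorem 1 fails for $E=K+1$. Subtracting $M$ shows that for every $M>(\sqrt K-1)^2/2$ the conclusion of Theorem 2(ii) can fail, and that for such $M$ the interval in Theorem 2(i) cannot be enlarged. We make no claim about localization for singular distributions.

## Outline of the proof

Throughout, $\lambda\in\mathbb H$, $\eta=\operatorname{Im}\lambda$, and $R$ is a bounded subset of $\mathbb H$. Constants are uniform in $\lambda\in R$. We write $R(E,\eta_0)=\{|\operatorname{Re}\lambda|\le E,\ 0<\eta\le\eta_0\}$.

For neighbours $x,y$, the *branch* $B=B_{xy}$ at $x$ is the component of $\mathbb B\setminus\{x\}$ containing $y$, rooted at $y$. Each $v\in B$ has $K$ children $v'$ and $K$ *forward branches* $B_{vv'}$. Let $S_n$ be the set of the $K^{n-1}$ vertices of $B$ at distance $n$ from $x$. A *property* of branches is a measurable condition on the potential in the branch, invariant under isomorphisms of rooted trees. It may depend on $\lambda$.

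Let $G$ and $G^B$ be the Green functions at $\lambda$ of $H$ and of its restriction to $B$. Put
$$\Gamma_{xy}=G^{B_{xy}}(y,y),\quad \gamma_{xy}=\operatorname{Im}\Gamma_{xy},\quad u(x)=\operatorname{Im}G(x,x),\quad s(x)=\eta+\sum_{y\sim x}\gamma_{xy}.$$
We write $\Gamma,\gamma,q$ for the values at the root of a generic branch, and $\Gamma_i,\gamma_i$ for those at its children. The $\Gamma_i$ are independent copies of $\Gamma$, independent of $q$. The standard recursions are
$$\Gamma=\frac{-1}{\lambda-q+\sum_{i=1}^K\Gamma_i},\qquad G(x,x)=\frac{-1}{\lambda-q(x)+\sum_{y\sim x}\Gamma_{xy}},\tag{1}$$
$$\gamma=|\Gamma|^2\Big(\eta+\sum_{i=1}^K\gamma_i\Big),\qquad u(x)=|G(x,x)|^2s(x).\tag{2}$$
If $x=x_0,\ y=x_1,\dots,x_n=v$ is the path from $x$ to $v\in B=B_{xy}$, then
$$\psi_x(v):=\frac{G(x,v)}{G(x,x)}=-G^B(y,v)=\prod_{j=1}^n(-\Gamma_{x_{j-1}x_j}).\tag{3}$$
The function $\psi_x$ solves $H\psi=\lambda\psi$ away from $x$. The resolvent identity gives
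$$u(x)=\eta\sum_{v\in\mathbb B}|G(x,v)|^2,\qquad \gamma_{xy}=\eta\sum_{v\in B_{xy}}|\psi_x(v)|^2.\tag{4}$$
In particular, if $v\in B_{xy}$ and $v'$ is a child of $v$, then
$$\gamma_{xy}\ge|\psi_x(v)|^2\gamma_{vv'}.\tag{5}$$

When $q=0$, $\Gamma$ is the root $w=w_\lambda\in\mathbb H$ of $Kw^2+\lambda w+1=0$. It satisfies $(|\lambda|+\sqrt K)^{-1}\le|w|\le K^{-1/2}$. It extends continuously to real $\lambda$, where $|w|>1/K$ exactly when $|\lambda|<K+1$.

To deal with large values of the potential we single out branches in which they can be avoided. Fix a level $M$: we take $M=1$ for Theorems 1 and 5, and a bound for $|q|$ when $\nu$ is assumed to have compact support. Every branch is $0$-safe. A branch is $(m+1)$-safe if $|q|\le M$ at its root and each of the $K+1$ vertices of $S_1\cup S_2$ has an $m$-safe forward branch. It is *safe* if it is $m$-safe for all $m$.

Let $\Omega_x$ be the event that at least two branches at $x$ are safe. This event does not depend on $\lambda$. If $|q|\le M$ everywhere, all branches are safe.

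The main results follow from two moment bounds.

**Theorem 5.** *For $0<E<K+1$ there are $\eta_0,\delta>0$ and $p>1$ such that, if $\nu(\{|q|>\delta\})\le\delta$, then*
$$\sup_{\lambda\in R(E,\eta_0)}\mathbb E\big[1_{\Omega_0}|G(0,0)|^p\big]<\infty.$$

**Theorem 6.** *Let $\nu$ have compact support.*

*(i) There is a $c>0$ such that $\sup_{\lambda\in R}\mathbb E(|\Gamma|^c+|\Gamma|^{-c})<\infty$.*

*(ii) Suppose that for some $\Lambda>1$,*
$$\lim_{n\to\infty}\ \inf_{\lambda\in R}\ \mathbb P\Big(\sum_{v\in S_n\cup S_{n+1}}|\psi_x(v)|\ge\Lambda^n\Big)=1.\tag{6}$$
*Then $\sup_{\lambda\in R}\mathbb E|G(0,0)|^p<\infty$ for some $p>1$.*

The first step towards these bounds is to show that $\gamma$ has a typical size $a$. This size may be extremely small, and we never need to estimate it. For $\rho\ge1$ call a branch *$\rho$-typical at scale $a$* if
$$\rho^{-1}\le|\Gamma|\le\rho,\qquad \rho^{-1}a\le\gamma\le\rho a.$$
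If this has positive probability, then $\eta\le\rho^3a$ by (2).

**Theorem 7.** *For every $R$ and $\epsilon>0$ there are $\delta>0$ and $\rho$ with the following property. If $\nu(\{|q|>\delta\})\le\delta$ and $\lambda\in R$, there is an $a>0$ such that, with probability at least $1-\epsilon$, a branch is $\rho$-typical at scale $a$ and $|\Gamma-w_\lambda|\le\epsilon$.*

**Theorem 8.** *Let $\nu$ have compact support and let $a=a(\lambda)$ be a median of $\gamma$. For every $\epsilon>0$ there is a $\rho$ such that, for all $\lambda\in R$, a branch is $\rho$-typical at scale $a$ with probability at least $1-\epsilon$.*

The second step is a packing argument. Heuristically, a resonance $|G(x,x)|=t$ supplies a fixed fraction of $u(v)$ at most vertices $v$ out to the distance $n$ given by $|w|^{-n}=t$. Only boundedly many vertices at distance $n$ can do this for the same $v$. So the resonance has probability at most about $K^{-n}$, which is $t^{-p}$ with $p>1$ when $K|w|>1$.

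The competition between $K^n$ and the decay of the Green function is that of [AW1]. There a density is used to produce resonances. Here we bound their probability from above, and no density is needed.

## Proofs of Theorems 1, 2 and 3

We use the following criterion ([K], Theorem 4.1). If a finite measure has Stieltjes transform $F$, and $\liminf_{\eta\downarrow0}\int_I|F(t+i\eta)|^p\,dt<\infty$ for some $p>1$, then the measure is absolutely continuous on the open interval $I$. By Fubini's theorem and Fatou's lemma, a uniform bound on $\mathbb E[1_{\Omega_x}|G(x,x)|^p]$ over $I+i(0,\eta_0]$ therefore implies that the spectral measure of $\delta_x$ is absolutely continuous in $I$, almost surely on $\Omega_x$.

A *chain* of length $m$ is a sequence $0=v_0,v_1,\dots,v_m$, lying in this order on a simple path, with $d(v_{i-1},v_i)\in\{1,2\}$. Given a property $\mathcal A$, the chain is *blocked* if no branch at $v_1,\dots,v_m$ disjoint from the path from $0$ to $v_m$ has $\mathcal A$. Put $b=\sup_R|\lambda|+M+K$.

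**Lemma 9.** *If $\mathcal A$ has probability at least $1-\epsilon$, then a blocked chain of length $m$ exists with probability at most $2(2K^2\epsilon)^m$. If none exists, every safe branch at $0$ contains a vertex $v$ with $d(0,v)\le2m$ and $|\psi_0(v)|\ge b^{-m}$ that has a forward branch with property $\mathcal A$.*

*Proof.* There are at most $2(2K^2)^m$ chains. Since $K\ge2$, each $v_i$ has a branch disjoint from the path. These branches are pairwise disjoint, so a given chain is blocked with probability at most $\epsilon^m$.

Suppose that $B_{vy}$ points away from $0$ and $|q(y)|\le M$. The equation $H\psi_0=\lambda\psi_0$ at $y$ shows that $|\psi_0|\ge|\psi_0(v)|/b$ at $y$ or at one of its children. Applying this $m$ times in an $m$-safe branch at $0$ gives a chain in that branch with $|\psi_0(v_i)|\ge b^{-i}$. If this chain is not blocked, one of the $v_i$ is the required vertex. ∎

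*Proof of Theorem 1.* Take $E<E'<K+1$, and let $P$ be the projection onto the singular subspace of $H$ in $(-E',E')$. By Theorem 5, for small $\delta$, we have $P\delta_x=0$ almost surely on $\Omega_x$, for every $x$.

The probability $\beta_m$ that a branch is not $m$-safe increases with $m$ and satisfies $\beta_0=0$, $\beta_{m+1}\le\delta+(K+1)\beta_m^K$. For $\delta\le1/(4K+4)$ induction gives $\beta_m\le2\delta$. Let $\mathcal A$ be the property that all forward branches at all vertices of $S_1\cup S_2$ are safe. It fails with probability at most $2K(K+1)\delta$.

Call $x$ singular if $P\delta_x\ne0$. Since
$$\sum_{v\sim y}P\delta_v=(H-q(y))P\delta_y,$$
every branch at a singular vertex has a singular vertex in $S_1\cup S_2$. Almost surely, therefore, no such branch has $\mathcal A$. If $0$ is singular, we obtain chains of singular vertices of every length, all of them blocked. For small $\delta$ this has probability zero by Lemma 9. The same holds at every vertex, so $P=0$ almost surely. ∎

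For Theorem 2 we verify (6) deterministically.

**Lemma 10.** *Suppose that $|q|\le M<K+1-\max(E,2\sqrt K)$ everywhere. There are $\eta_0,c>0$ and $\Lambda>1$ such that for all $\lambda\in R(E,\eta_0)$ and $n\ge1$,*
$$\sum_{v\in S_n\cup S_{n+1}}|\psi_x(v)|\ge c\Lambda^n.$$

*Proof.* Define $h_0=0$, $h_1=1$ and $Kh_{j+1}=\lambda h_j-h_{j-1}$. Then $h_j=\sum_{l=0}^{j-1}r_1^lr_2^{j-1-l}$, where $r_1,r_2$ are the roots of $Kr^2-\lambda r+1$. For $\lambda\in[-E,E]$ we have $|r_1r_2|=1/K$ and
$$K(1-|r_1|)(1-|r_2|)=K+1-\max(|\lambda|,2\sqrt K)>M.$$
By continuity there are $\eta_0>0$, $\Lambda>1$ and $\theta<1$ such that on $R(E,\eta_0)$,
$$\Lambda|r_i|\le\theta,\qquad \frac MK\sum_{j\ge1}|h_j|\Lambda^j\le\frac{M\Lambda}{K(1-\Lambda|r_1|)(1-\Lambda|r_2|)}\le\theta.$$

Let $\psi=\psi_x$, $\sigma_j=\sum_{S_j}\psi$ and $\sigma_0=\psi(x)/K$. Summing the equation $H\psi=\lambda\psi$ over $S_j$ gives $K\sigma_{j-1}-\lambda\sigma_j+\sigma_{j+1}=-\sum_{S_j}q\psi$. Multiply by $h_j$ and sum over $1\le j\le l$ to get
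$$\psi(x)=Kh_{l+1}\sigma_l-h_l\sigma_{l+1}-\sum_{j=1}^lh_j\sum_{S_j}q\psi.$$
The same identity holds for each of the $K$ forward branches at each vertex of $S_i$. With $\tau_i=\sum_{S_i}|\psi|$ and $\tau_0=1/K$ it follows that, for all $i\ge0$,
$$K\tau_i\le K|h_{l+1}|\tau_{i+l}+|h_l|\tau_{i+l+1}+M\sum_{j=1}^l|h_j|\tau_{i+j}.$$
Taking $l=n-i$ gives
$$\max_{i\le n}\Lambda^{-i}\tau_i\le C\Lambda^{-n}(\tau_n+\tau_{n+1})+\theta\max_{i\le n}\Lambda^{-i}\tau_i.$$
The maximum is at least $1/K$, and the lemma follows. ∎

*Proof of Theorem 2.* Under the hypothesis of (i), Lemma 10 applies to every $E<K+1-M$ and gives (6) with a slightly smaller $\Lambda$. Theorem 6(ii) then proves (i).

In (ii) the spectrum lies in $[-2\sqrt K-M,2\sqrt K+M]$, and (i) covers the interior of this interval. An eigenvector at an endpoint would satisfy $\langle f,\Delta f\rangle=\pm2\sqrt K\|f\|^2$. It would then be an eigenvector of $\Delta$, which has none. ∎

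*Proof of Theorem 3.* Choose $R=I+i(0,\eta_0]$ with $\sup_RL<\log K$. Let $v^-$ denote the parent of $v$. By (3) and the concavity of the logarithm,
$$\log\sum_{v\in S_n}|\psi_x(v)|\ge(n-1)\log K+\sum_{j=1}^nK^{1-j}\sum_{v\in S_j}\log|\Gamma_{v^-v}|.$$
The $j$th term is an average of $K^{j-1}$ independent variables with mean $-L(\lambda)$. By Theorem 6(i) its standard deviation is at most $CK^{-j/2}$. So the right side has bounded variance, and Chebyshev's inequality gives (6) whenever $0<\log\Lambda<\log K-\sup_RL$. Now apply Theorem 6(ii). ∎

## Proofs of Theorem 7 and Theorem 8

The first proof rests on the convexity of the function $|z-w|^2/\operatorname{Im}z$ used in [FHS]. We normalize it by a quantile of $\gamma$, which keeps it useful outside the free spectrum. For regular distributions the closeness of $\Gamma$ to $w$ was proved, with a rate, in [DS]. Recursive bounds on the lower tail of $\gamma$ appear in [AW2], and our last step is a rescaled form of the zero-one law of [AW1].

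*Proof of Theorem 7.* Let $\nu_n$ converge weakly to the point mass at $0$ and let $\lambda_n\in R$. It suffices to find a subsequence and scales $a_n$ along which $\Gamma-w\to0$ in probability and $\log(\gamma/a_n)$ is tight. We suppress $n$ and pass to subsequences freely. In particular $w\to w_\infty$, with $0<K|w_\infty|^2\le1$.

Choose $a$ with $\mathbb P(\gamma<a)\le1/(2K+2)\le\mathbb P(\gamma\le a)$. Put $g=\gamma/a$ and $W=(1+|\Gamma|^2)/g$. Indices $i$ and $ij$ refer to children and grandchildren of the root. If $|q|\le1$, then (1) and (2) give
$$W=\frac{1+|\lambda-q+\sum\Gamma_i|^2}{\eta/a+\sum g_i}\le C\Big(\frac1{\max_ig_i}+\sum_i\frac{|\Gamma_i|^2}{g_i}\Big)\le C\Big(\frac1{\max_ig_i}+\sum_i\frac1{\max_jg_{ij}}\Big).$$
Hence there is a $C_1>1$ such that for all $t>0$,
$$\mathbb P(g<t/C_1)\le\mathbb P(W>C_1/t)\le(K+1)\,\mathbb P(g<t)^K+o(1).$$
The numbers $f_j=(K+1)\limsup\mathbb P(g<C_1^{-j})$ thus satisfy $f_0\le1/2$ and $f_{j+1}\le f_j^2$. It follows that $\limsup\mathbb P(W>C_1^{j+1})\le2^{-2^j}$. So $W$ is tight and its limiting distributions have finite mean. The same is true of $1/g$, $X$ and $|Y|$, where
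$$X=\frac{|\Gamma-w|^2}g,\qquad Y=\frac{\Gamma-w}g,$$
since each is at most $2W$.

Set $g_0=\eta/a$ and $Y_0=0$, and define
$$\Sigma=\sum_{i=0}^Kg_i,\qquad Y_*=\frac1\Sigma\sum_{i=0}^Kg_iY_i,\qquad V=\sum_{i=0}^Kg_i|Y_i-Y_*|^2=\sum_{i=1}^KX_i-\Sigma|Y_*|^2.$$
By (1) and (2), $\Gamma-w=w\Gamma(\Sigma Y_*-q)$ and $g=|\Gamma|^2\Sigma$. Therefore
$$X=|w|^2\Big(\sum_{i=1}^KX_i-V-2q\operatorname{Re}Y_*+\frac{q^2}\Sigma\Big),\qquad \overline\Gamma\,Y=w\Big(Y_*-\frac q\Sigma\Big).\tag{7}$$
The terms containing $q$ tend to zero in probability.

Pass to a joint limit in distribution of $X,X_1,\dots,X_K,V$, and then take expectations. For the limiting variables,
$$\mathbb EX=|w_\infty|^2(K\,\mathbb EX-\mathbb EV).$$
As $K|w_\infty|^2\le1$, the limit of $V$ vanishes. Since $1/g_i$ is tight, $Y_i-Y_*\to0$ in probability for $1\le i\le K$. But $Y_1$ and $Y_2$ are independent copies of $Y$. Thus $Y$ and $Y_*$ converge in probability to the same constant $y$.

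If $y\ne0$, then (7) gives $\overline\Gamma\to w_\infty$. Both $\Gamma$ and $w_\infty$ lie in the closed upper half plane, so $w_\infty$ is real and $\Gamma-w\to0$. If $y=0$, then $(\Gamma-w)/g\to0$. In either case
$$1_{\{g\le T\}}(\Gamma-w)\to0\quad\text{in probability, for every }T.\tag{8}$$
Since $g\ge|\Gamma|^2g_i$ for each $i$, this implies
$$\mathbb P(g\le T)\le\mathbb P\big(g\le4T/|w_\infty|^2\big)^K+o(1).$$
Let $g$ converge in distribution on $[0,\infty]$, and let $\alpha$ be the limiting mass of $[0,\infty)$. Then $1/(2K+2)\le\alpha\le\alpha^K$, so $\alpha=1$. Hence $g$ is tight, and (8) gives $\Gamma-w\to0$. ∎

The second proof starts from a Thouless type formula for trees (see [BBGSS] and [HM]), whose derivation we include. The use of (2) to relate $L$ to fluctuations of $\gamma$ goes back to [ASW].

*Proof of Theorem 8.* Since $q$ is bounded, $\Gamma$ and $G=G(x,x)$ stay in a compact subset of $\mathbb H$ when $\lambda$ does. So we may differentiate in $\lambda$ under expectations. By (1), $G=\Gamma_{yx}/(1-\Gamma_{xy}\Gamma_{yx})$ for $y\sim x$. Differentiating this and (1) gives
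$$\frac{G'}G=\frac{\Gamma_{yx}'}{\Gamma_{yx}}+G(x,x)\Gamma_{xy}'+G(y,y)\Gamma_{yx}',\qquad \frac{G'}G=G\Big(1+\sum_{y\sim x}\Gamma_{xy}'\Big).$$
Take expectations and eliminate $\mathbb E[G(x,x)\Gamma'_{xy}]$. The result is
$$\frac d{d\lambda}\big[(K-1)\mathbb E\log G-(K+1)\mathbb E\log\Gamma\big]=-2\,\mathbb EG.$$
Let $\mu$ be the spectral measure of $\delta_0$. Integrating, and comparing real parts as $\lambda\to i\infty$, we find
$$(K+1)L+(K-1)\mathbb E\log|G|=2\,\mathbb E\int\log|t-\lambda|\,d\mu(t)\le C.\tag{9}$$

Let $y_0,\dots,y_K$ be the neighbours of $0$ and put $t_i=\gamma_{0y_i}/s(0)$. By (2),
$$2(K+1)L=\mathbb E\sum_{i=0}^K\log\frac{1-t_i}{t_i}.$$
For $z_1,z_2\in\mathbb H$ the Cauchy–Schwarz inequality gives
$$\operatorname{Im}\frac{z_1z_2}{z_1+z_2}=\frac{|z_2|^2\operatorname{Im}z_1+|z_1|^2\operatorname{Im}z_2}{|z_1+z_2|^2}\ge\frac{\operatorname{Im}z_1\operatorname{Im}z_2}{\operatorname{Im}z_1+\operatorname{Im}z_2}.$$
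For $z_1=\Gamma_{0y_i}$ and $z_2=-1/\Gamma_{y_i0}$ the left side is $u(y_i)$. Thus
$$u(y_i)\ge s(0)\,t_i(1-t_i)\ge\tfrac12\min(\gamma_{0y_i},\gamma_{0y_j})\qquad(j\ne i).\tag{10}$$
Since $|G(0,0)|^2=u(0)/s(0)$ and $u(y_i)$ is distributed as $u(0)$,
$$2\,\mathbb E\log|G|\ge\frac1{K+1}\,\mathbb E\sum_{i=0}^K\log\big(t_i(1-t_i)\big).$$
Substituting into (9), we obtain
$$\mathbb E\sum_{i=0}^K\big(K\log(1-t_i)-\log t_i\big)\le C.$$

Order the $t_i$ as $t_{(0)}\ge\dots\ge t_{(K)}$. Then $1-t_{(0)}\ge t_{(1)}$, and $1-t_{(i)}\ge1/2$ for $i\ge1$. So the sum is at least $\log(t_{(1)}/t_{(K)})-K^2\log2$, and
$$\mathbb E\log\big(t_{(1)}/t_{(K)}\big)\le C.$$
The ratio here is that of the second largest to the smallest of $K+1\ge3$ independent copies of $\gamma$. It exceeds $T$ if two copies exceed $Ta$ and a third is at most $a$. It also exceeds $T$ if two copies are at least $a$ and a third is less than $a/T$. Therefore, for $T>1$,
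$$\mathbb P(\gamma>Ta)^2+\mathbb P(\gamma<a/T)\le C/\log T.$$
The bounds on $|\Gamma|$ now follow from
$$|\Gamma|^2\le\gamma/\gamma_1,\qquad |\Gamma|^{-1}\le b+\sum_i|\Gamma_i|,\tag{11}$$
which are consequences of (1) and (2). ∎

## Analysis of resonances

Call the branch $B_{xy}$ *minor* if $\gamma_{xy}\le s(x)/2$. Of any two branches at $x$, at least one is minor. For $v\in B=B_{xy}$ define
$$J_x(v)=\frac{\operatorname{Im}G^B(v,v)}{|\psi_x(v)|^2},$$
which depends only on the potential in $B$. We say that $x$ *controls* $v$ if $v$ lies in a minor branch at $x$ and $J_x(v)\le u(x)$. The following lemma is the packing argument. Its last step is the mass transport principle (see [LP]).

**Lemma 11.** *If $v$ lies in a minor branch at $x$, then*
$$u(v)\ge\tfrac12|\psi_x(v)|^2u(x).\tag{12}$$
*For every $n\ge1$ and every measurable $f\ge0$,*
$$\mathbb E\sum_{d(0,v)=n}1_{\{0\text{ controls }v\}}\,f(u(v))\le8\,\mathbb Ef(u(0)).\tag{13}$$

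*Proof.* Extend $G^B$ by zero outside $B=B_{xy}$. For $v\in B$ and any vertex $z$, the resolvent identity and (3) give
$$G(v,z)=G^B(v,z)+\psi_x(v)G(x,z).\tag{14}$$
If $B$ is minor, then (2), (4) and (14) show that
$$\eta\sum_{z\notin B}|G(v,z)|^2=|\psi_x(v)|^2|G(x,x)|^2\big(s(x)-\gamma_{xy}\big)\ge\tfrac12|\psi_x(v)|^2u(x).$$
This proves (12). Equation (14) also gives
$$u(v)\le2|\psi_x(v)|^2\big(J_x(v)+u(x)\big).$$
So if $x$ controls $v$, the set $\mathbb B\setminus B$ carries at least one eighth of $\sum_z|G(v,z)|^2$.

For fixed $v$, these sets are disjoint for different $x$ at distance $n$ from $v$. Hence at most $8$ such $x$ control $v$. Finally, an automorphism of $\mathbb B$ exchanges $0$ and $v$, so the left side of (13) equals
$$\mathbb E\sum_{d(0,v)=n}1_{\{v\text{ controls }0\}}\,f(u(0))\le8\,\mathbb Ef(u(0)).\qquad ∎$$

Conditioned on a resonance at $0$, the branches at $0$ need not be well behaved. The next lemma moves the resonance to a nearby vertex where they are. Put
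$$U=\max\Big(|G(0,0)|,\sqrt{u(0)/a}\Big).$$

**Lemma 12.** *Suppose that a branch is $\rho$-typical at scale $a$ with probability at least $1-\epsilon$, and that a property $\mathcal C$ has probability at least $1-\epsilon$. Given $T>0$, let $\pi$ be the probability that $u(0)\ge Ta$ and at least two branches at $0$ have $\mathcal C$. Then for all $m\ge1$,*
$$\mathbb P\big(\Omega_0,\ U>2\rho^2b^{2m}\sqrt T\big)\le2(4K^3\epsilon)^m+3K^{2m+1}\pi.$$

*Proof.* Let $\mathcal A$ be the property that a branch is $\rho$-typical and all forward branches at its root have $\mathcal C$. It fails with probability at most $2K\epsilon$.

Exclude the event that there is a blocked chain of length $m$. Exclude also the translates of the event defining $\pi$ to the at most $3K^{2m+1}$ vertices within distance $2m+1$ of $0$. By Lemma 9 the total excluded probability is at most the stated bound.

On $\Omega_0$ there is a safe minor branch at $0$. By Lemma 9 it contains a vertex $v$ with $d(0,v)\le2m$ and $|\psi_0(v)|\ge b^{-m}$, and a child $v'$ of $v$ such that $B_{vv'}$ has $\mathcal A$. By (5),
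$$s(0)\ge b^{-2m}a/\rho.$$
The vertex $v'$ has $K\ge2$ branches with $\mathcal C$, so $u(v')<Ta$. Also $|\psi_0(v')|\ge b^{-m}/\rho$. Now (12) gives $u(0)\le2\rho^2b^{2m}Ta$, and (2) gives $|G(0,0)|^2\le2\rho^3b^{4m}T$. ∎

It remains to estimate $J$. Let $x=x_0,x_1,\dots,x_n=v$ be the path from $x$ to $v\in B$. For $1\le j\le n$ put
$$\zeta_j=\lambda-q(x_j)+\sum_z\Gamma_{x_jz},$$
where $z$ runs over the children of $x_j$ off the path. There are $K-1$ of them for $j<n$ and $K$ for $j=n$. The variables $\zeta_1,\dots,\zeta_n$ are independent.

On a branch leaving the path at $x_j$ we have $G^B(v,\cdot)=G^B(v,x_j)\psi_{x_j}$. So the numbers $\chi_j=G^B(v,x_j)/G^B(v,x_1)$ satisfy
$$\chi_0=0,\qquad\chi_1=1,\qquad\chi_{j+1}=\zeta_j\chi_j-\chi_{j-1}\quad(1\le j<n).$$
Since $\operatorname{Im}G^B(v,v)=\eta\sum_z|G^B(v,z)|^2$, (3) and (4) give
$$J_x(v)=\sum_{j=1}^n|\chi_j|^2\operatorname{Im}\zeta_j.\tag{15}$$

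**Lemma 13.** *For every $0<\epsilon<1/2$ there is an $\epsilon'=\epsilon'(K,\epsilon)>0$ with the following property. Suppose that $Z\subset\mathbb C$, $A\ge\sqrt2$ and $C_0$ are such that:*

*(a) every product of $j\ge0$ matrices $\begin{pmatrix}\zeta&-1\\1&0\end{pmatrix}$, each with its own $\zeta\in Z$, has norm at most $C_0A^j$;*

*(b) the variable $\zeta=\lambda-q+\Gamma_1+\dots+\Gamma_{K-1}$ satisfies $\mathbb P\big(\zeta\in Z,\ \operatorname{Im}(\zeta+\Gamma_K)\le C_0a\big)\ge1-\epsilon'$;*

*(c) a branch is $\rho$-typical at scale $a$ with probability at least $1-\epsilon$.*

*Then for all integers $m,N\ge1$,*
$$\mathbb P\big(\Omega_0,\ U>2\rho^2C_0^{3/2}(b^2A^N)^m\big)\le2(4K^3\epsilon)^m+48K^2\Big(\frac{K^2}{((1-\epsilon)K)^N}\Big)^m.\tag{16}$$

*Proof.* Let $n=Nm$ and $T=C_0^3A^{2n}$. Call $v\in S_n$ good if $\zeta_j\in Z$ for $j<n$ and $\operatorname{Im}\zeta_j\le C_0a$ for $j\le n$. By (a) and (15), a good vertex has $J_x(v)\le Ta$.

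Put $r=1-\epsilon'$. A given vertex is good with probability $P_n\ge r^n$. Suppose that the paths to two vertices of $S_n$ share exactly $j$ vertices of $B$. If $j<n$, drop the conditions at the last common vertex; the remaining distinct conditions are independent. So both vertices are good with probability at most $P_n^2r^{-j-1}$, and this bound also holds for $j=n$.

Such pairs form a fraction at most $K^{1-j}$ of all pairs. The number $\mathcal N$ of good vertices therefore satisfies
$$\frac{\operatorname{Var}\mathcal N}{(\mathbb E\mathcal N)^2}\le\sum_{j\ge1}K^{1-j}(r^{-j-1}-1).$$
Choose $\epsilon'\le\epsilon$ so that the right side is at most $\epsilon/4$. By Chebyshev's inequality, the property $\mathcal C$ that $\mathcal N\ge((1-\epsilon)K)^n/(2K)$ has probability at least $1-\epsilon$.

If $u(0)\ge Ta$ and two branches at $0$ have $\mathcal C$, then one of them is minor and $0$ controls all its good vertices. So (13) with $f=1$ gives $\pi\le16K((1-\epsilon)K)^{-n}$. Now apply Lemma 12. ∎

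## Proofs of Theorem 5 and Theorem 6

*Proof of Theorem 5.* Since $E<K+1$, we can choose $R=R(E,\eta_0)$ and $A$ with $\sup_R|w_\lambda|^{-1}<A<K$.

At $\zeta=\lambda+(K-1)w=-w-1/w$, the matrix in Lemma 13 has eigenvalues $-w$ and $-1/w$, with eigenvectors $(-w,1)$ and $(-1/w,1)$. Since $|w-1/w|\ge\sqrt K-1/\sqrt K$, the diagonalizing matrix and its inverse are bounded uniformly on $R$. In this basis the matrices for nearby $\zeta$ have norm at most $A$. Hence (a) holds when $Z$ is a disc of small fixed radius about $\lambda+(K-1)w$.

Choose $N$ so large that $Q=b^2A^N<K^{N-2}$. Then choose $\epsilon$ so small that
$$4K^3\epsilon<Q^{-1},\qquad K^2((1-\epsilon)K)^{-N}<Q^{-1}.$$
By Theorem 7 and the bound $\eta\le\rho^3a$, conditions (b) and (c) hold for small $\delta$, after enlarging $C_0$. Thus (16) gives a $p'>1$ such that
$$\mathbb P\big(\Omega_0,\ |G(0,0)|>CQ^m\big)\le CQ^{-p'm}$$
for all $m\ge1$ and $\lambda\in R$. Any $p\in(1,p')$ has the required property. ∎

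*Proof of Theorem 6.* Now $\Omega_0$ has probability one, and $a$ is a median of $\gamma$. The exponent $c\in(0,1)$ may decrease from line to line.

(i) Fix $\epsilon=1/(8K^3)$. By Theorem 8 the hypotheses of Lemma 13 hold with $Z=\{|\zeta|\le A-1\}$, for sufficiently large $A$, $C_0$ and $\rho$. For large $N$ the right side of (16) is at most $C2^{-m}$. Hence $\mathbb E(u(0)/a)^c\le C$.

By (10), $\mathbb P(\gamma>2Ta)^2\le\mathbb P(u(0)>Ta)$. By Lemma 9, with $\mathcal A$ the property of being $\rho$-typical, and by (5), we have $\mathbb P(\gamma<b^{-2m}a/\rho)\le2^{1-m}$. Consequently
$$\mathbb E\big[(\gamma/a)^c+(a/\gamma)^c\big]\le C.\tag{17}$$
Part (i) follows from (11) and the Cauchy–Schwarz inequality.

(ii) By (i), (17) and the bound $\eta\le Ca$, the $c$th moments of $1+|\zeta_j|$ and $\operatorname{Im}\zeta_j/a$ are bounded. Since $|\chi_j|\le\prod_{i<j}(1+|\zeta_i|)$, independence and (15) give
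$$\mathbb E\big(J_x(v)/a\big)^{c/2}\le C^n\qquad(v\in S_n).$$
By Markov's inequality and a union bound there is an $A>1$ such that, with probability at least $1-2^{-n}$,
$$J_x(v)\le A^{2n}a\quad\text{for all }v\in S_n\cup S_{n+1}.$$
Let $\mathcal C_n$ be the property that both this and the inequality in (6) hold. Its probability tends to one, uniformly on $R$.

Put $\mathcal M=\mathbb EU$, which is finite for each $\lambda$ because $|G(0,0)|\le1/\eta$. Suppose that $u(0)\ge A^{2n}a$ and two branches at $0$ have $\mathcal C_n$. One of them is minor, and $0$ controls all of its vertices in $S_n\cup S_{n+1}$. By (12),
$$\sum_{v\in S_n\cup S_{n+1}}\sqrt{u(v)/a}\ \ge\ (\Lambda A)^n/\sqrt2.$$
Apply (13) with $f(u)=\sqrt{u/a}$ at distances $n$ and $n+1$. It shows that the probability of this event satisfies
$$\pi\le16\sqrt2\,\mathcal M\,(\Lambda A)^{-n}.$$

Choose $N$ with $\Lambda^N\ge2K^2b^2$ and put $Q=b^2A^N$. Choose $\epsilon$ with $4K^3\epsilon\le1/(2Q)$, and take $\rho$ from Theorem 8. Lemma 12, with $n=Nm$ and $T=A^{2n}$, gives
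$$\mathbb P(U>CQ^m)\le C(1+\mathcal M)(2Q)^{-m}\qquad(m\ge m_0),\tag{18}$$
where $C$ and $m_0$ do not depend on $\lambda$. Summing the tail, we find for every $m_1\ge m_0$ that
$$\mathcal M\le CQ^{m_1}+C'(1+\mathcal M)2^{-m_1}.$$
Taking $m_1$ with $C'2^{-m_1}\le1/2$ bounds $\mathcal M$ uniformly on $R$. Then (18) bounds $\mathbb EU^p$ for any $p>1$ with $Q^{p-1}<2$. ∎

## Proof of Proposition 4

This is the fractional moment argument of [A]. The Green function of $\Delta$ is $G_0(x,y)=(-w)^{d(x,y)}\,w/(1-w^2)$. For $\operatorname{Re}\lambda\ge E$ we have $K|w|+1/|w|\ge E>K+1$, so $\sup|w|<1/K$ on this set. Hence there is an $\alpha\in(0,1)$ such that $\sum_y|G_0(x,y)|^\alpha\le C_1$ there.

For every $z\in\mathbb C$ and $\epsilon\le2M$,
$$\mathbb E\frac{q^\alpha}{|q-z|^\alpha}\le\epsilon^\alpha\,\mathbb E\frac1{|q-z|^\alpha}+\frac{C\epsilon}{(2M+|z|)^\alpha}\le\kappa\,\mathbb E\frac1{|q-z|^\alpha},\qquad\kappa=\epsilon^\alpha+C\epsilon.$$
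As a function of $q(y)$, $G(y,0)$ is a constant multiple of $(q(y)-z)^{-1}$ for some $z$. So the identity $G=G_0-G_0qG$ shows that the bounded function $f(x)=\mathbb E|G(x,0)|^\alpha$ satisfies
$$f(x)\le|G_0(x,0)|^\alpha+\kappa\sum_y|G_0(x,y)|^\alpha f(y).$$
If $\epsilon$ is so small that $\kappa C_1\le1/2$, iteration gives $\sum_xf(x)\le2C_1$.

By monotone convergence, for each $t>E$ we have almost surely
$$\lim_{\eta\downarrow0}\|(H-t-i\eta)^{-1}\delta_0\|<\infty.$$
Since $\nu$ has a density, the Simon–Wolff criterion [SW] implies that the spectrum in $(E,\infty)$ is almost surely pure point. ∎
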